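# Maximal regularity for Hamilton–Jacobi equations without viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u_t-\nu\Delta u+|Du|^p=f$ in dimension $N$, with $p>1$, $\nu\ge 0$ and $f$ bounded below. We prove that if $f\in L^r$ and $r>\max\{1,N/p\}$, then each term on the left lies in $L^r_{\rm loc}$. The estimate is linear in $f$ and uniform in $\nu$, and it holds for the first-order equation $\nu=0$. The range of $r$ is optimal. We deduce the optimal Hölder exponents. For the first-order equation we also find the sharp exponential integrability of $Du$ when $f$ is bounded, and the sharp order of the Sobolev exponent for rough Hamiltonians of small contrast.

## 1. Introduction

Consider
$$u_t-\nu\Delta u+|Du|^p=f(t,x),\qquad x\in\mathbb R^N,\quad p>1,\quad \nu\ge0, \tag{1.1}$$
and put $p'=p/(p-1)$. Coercivity of the Hamiltonian regularizes solutions even when $\nu=0$ and the data are rough. We ask how much regularity it gives. The most one can hope for is *maximal regularity*: each term on the left of (1.1) is as integrable as $f$.

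### Previous results

**Without viscosity.** Hölder estimates independent of the smoothness of the data were proved by Schwab [Sc] and Cannarsa–Cardaliaguet [CC], among others. Chan and Vasseur [CV] gave a proof by De Giorgi's method. Cardaliaguet–Silvestre [CS] and Stokols–Vasseur [SV] treated sources $f\in L^r$ that are bounded below, for $r>1+N/p$, with an unspecified Hölder exponent.

The strongest Sobolev estimate we know of is due to Cardaliaguet, Porretta and Tonon [CPT]. For $f$ bounded below and $r>1+N/p$, they prove $u_t,|Du|^p\in L^{1+\varepsilon}_{\rm loc}$ for some small $\varepsilon>0$. They allow rough Hamiltonians, and they pose the quantification of $\varepsilon$ as an open problem.

**With viscosity $\nu=1$.** P.-L. Lions conjectured maximal regularity for the stationary equation when $r>N/p'$; see Cirant–Goffi [CG1] for the resolution. The parabolic threshold is
$$q_c=(N+2)/p'.$$
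Parabolic estimates above $q_c$ are due to Cirant–Goffi [CG2] and, in the full superquadratic range, to Cirant [C]. Kong and Zeng [KZ] reached $r=q_c$ for $p>2$ and equi-integrable families of sources.

These results allow $f$ to change sign, but they rely on the diffusion. Estimates that are linear in $\|f\|_{L^r}$ are listed as open in Goffi's survey [G].

### New results

Let $H:\mathbb R^N\to\mathbb R$ satisfy
$$H\text{ is convex},\qquad \Lambda^{-1}|\xi|^p\le H(\xi)\le\Lambda|\xi|^p. \tag{H}$$
Let $Q=(-T,T)\times B_R$ and $\kappa Q=(-\kappa T,\kappa T)\times B_{\kappa R}$. We write $\langle g\rangle_E$ for the mean of $g$ over $E$, and $[g]_{r,E}=\langle|g|^r\rangle_E^{1/r}$.

As in [CV], we use only two differential inequalities. Given $f\ge0$ and $0\le\delta\le\frac12$, we consider bounded continuous functions $u$ on $Q$, with $Du\in L^p_{\rm loc}$, such that
$$\begin{cases}u_t-\nu\Delta u+H(Du)\ge0&\text{in the viscosity sense},\\ u_t-\nu\Delta u+(1-\delta)H(Du)\le f&\text{in the sense of distributions}.\end{cases}\tag{S}$$
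Put $\omega=\operatorname{osc}_Qu$.

**Theorem 1.** *Let $\max\{1,N/p\}<r<\infty$. There are $\delta_0,C>0$, depending only on $N,p,\Lambda,r$, with the following property. If $\nu\ge0$, $\delta\le\delta_0$, $f\in L^r(Q)$ and $u$ satisfies (S), then*
$$[u_t]_{r,\frac12Q}+[\nu D^2u]_{r,\frac12Q}+\big[|Du|^p\big]_{r,\frac12Q}\le C\Big([f]_{r,Q}+\frac\omega T+\frac{\nu\omega}{R^2}+\frac{\omega^p}{R^p}\Big).\tag{1.2}$$

The theorem applies to $u_t-\nu\Delta u+G(t,x,Du)=f$ whenever
$$f\ge-M,\qquad (1-\delta_0)H-M\le G\le H+M,$$
on replacing $u$ by $u+2Mt$. No smoothness or convexity of $G$ enters the estimate. In particular it covers $G=h(t,x)|\xi|^p$, with $h$ positive and continuous, on small cylinders. For $\nu=0$ and continuous $f$, viscosity subsolutions are distributional subsolutions [CPT, Lemma 2.3].

The theorem is also new for $\nu=1$. For every $p\ge2$ its range extends below $q_c$, and for $p\ge N$ it contains every $r>1$.

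For the Cauchy problem we obtain a complete answer.

**Theorem 2.** *Let $1<r<\infty$. For $0\le f\in C^1_c((0,\infty)\times\mathbb T^N)$, let $u$ be the viscosity solution of (1.1) with $u(0)=0$. If $r>N/p$, then for all $\nu\ge0$*
$$\|u_t\|_{L^r}+\|\nu D^2u\|_{L^r}+\big\||Du|^p\big\|_{L^r}\le C(N,p,r)\,\|f\|_{L^r},$$
*with norms over $(0,\infty)\times\mathbb T^N$. If $r\le N/p$, then for each fixed $\nu\ge0$ the ratio $\||Du|^p\|_{L^r}/\|f\|_{L^r}$ is unbounded.*

Section 6 shows also that neither the lower bound on $f$ nor the convexity of $H$ can be dropped from Theorem 1.

**Corollary 3 (optimal Hölder exponents).** *In Theorem 1 let $r>1+N/p$. Then, in $\frac14Q$ and uniformly in $\nu\in[0,1]$,*
$$|u(t,x)-u(t',x')|\le C\big(|x-x'|^\alpha+|t-t'|^\beta\big),\qquad \alpha=\frac{pr-N-p}{pr-p+1},\quad \beta=\frac{pr-N-p}{pr+N(p-1)}.$$
*Here $C$ depends also on $Q$, $\omega$ and $\|f\|_{L^r}$. For $\nu=0$ neither exponent can be increased.*

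Theorem 1 also yields a linear estimate for sources of both signs.

**Corollary 4.** *Let $\nu=1$, $p>2$ and $q_c\le r<\infty$. There are $\varepsilon_0,C>0$, depending only on $N,p,r$, with the following property. If $T=R^2$, $u\in W^{2,1}_r(Q)$ solves (1.1), and $\|f_-\|_{L^{q_c}(Q)}<\varepsilon_0$, then (1.2) holds.*

The smallness condition holds on all sufficiently small cylinders. So for (1.1) this contains the maximal regularity theorems of [C] and [KZ]. For $r>q_c$ it gives polynomial dependence on the data.

Our last result concerns bounded sources and rough Hamiltonians, the setting of [CV].

**Theorem 5.** *Let $\nu=0$, $H=|\xi|^p$ and $f\equiv M$. There are $c,C,\delta_1>0$, depending only on $N,p$, such that solutions of (S) have the following properties.*

*(a) If $0<\delta\le\delta_1$, then $|Du|^p\in L^r_{\rm loc}$ for $r<c\,\delta^{-1/2}$. There is a solution for which this fails for all $r>C\delta^{-1/2}$.*

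*(b) If $\delta=0$ and $M_*=M+\omega/T+\omega^p/R^p>0$, then*
$$\Big\langle\exp\big(c\,|Du|^{p/2}/\sqrt{M_*}\big)\Big\rangle_{\frac12Q}\le C .$$
*The power $p/2$ cannot be increased.*

Part (a) answers the quantification problem of [CPT], up to constant factors, when the ratio of the two coercivity constants is close to one. We do not determine the exponent for large ratios.

### Method

Theorem 1 follows from a level-set inequality in the style of Caffarelli–Peral [CP] and Acerbi–Mingione [AM]. We use intrinsic cylinders, as in [CPT], chosen here to interpolate between the first-order and the parabolic scaling.

The main step is Proposition 9. It says that if the source is small in $L^1$, then $Du$ is bounded by a universal constant outside a set of small measure. The possible obstruction is a thin well in the graph of $u$, which integral norms do not see but which later spreads.

We exclude such wells by running the stopping argument on averages of $|Du|^s$ with $s>N$, and by a comparison lemma whose error is only integrated in time. This is where $pr>N$ is used. Theorem 5 has a separate proof, which uses no covering argument.

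## 2. Reduction to regular solutions

Call a continuous viscosity supersolution of $u_t-\nu\Delta u+H(Du)=0$ *regular* if $Du$ is bounded and the distribution
$$g=u_t-\nu\Delta u+H(Du)$$
is a bounded nonnegative function. We use the standard theory of viscosity solutions [CIL].

**Lemma 6.** *Let $u$ satisfy (S) with $f\in L^1(Q)$, and let $Q'\Subset Q$ be a cylinder. There are regular supersolutions $u_k$ in $Q'$, converging uniformly to $u$, such that*
$$0\le g_k\le f_k+\delta H(Du_k)\quad\text{a.e.},$$
*where $f_k$ is the mollification of $f$ at scale $1/k$. If $\nu=0$, the $u_k$ are Lipschitz.*

*Proof.* Let $v$ be the mollification of $u$ at scale $1/k$. By Jensen's inequality,
$$v_t-\nu\Delta v+(1-\delta)H(Dv)\le f_k\quad\text{near }\overline{Q'}.$$
Cut $v$ off outside a neighbourhood of $\overline{Q'}$, so that $v\in C_c^\infty(\mathbb R^{1+N})$. Choose a bounded Lipschitz $F\ge0$ that equals $f_k$ in $Q'$ and dominates the left side above everywhere.

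The inf-convolutions of $u$ in $(t,x)$ are Lipschitz. They satisfy the first inequality of (S) in $Q'$ and converge uniformly there. Adding a small constant and extending, we obtain a bounded Lipschitz $\psi\ge v$ on $\mathbb R^{1+N}$ which is a supersolution in $Q'$ and tends to $u$ uniformly in $Q'$ as $k\to\infty$.

Let $w$ be the bounded viscosity solution of the obstacle problem
$$\max\{w_t-\nu\Delta w+(1-\delta)H(Dw)-F,\ w-\psi\}=0\ \text{ in }(-T,T)\times\mathbb R^N,\qquad w(-T)=v(-T).$$
To construct it, modify $H$ outside a large ball so that it is globally Lipschitz. Then use comparison and Perron's method, with barriers $v$ and $v+C(t+T)$. Comparison with spatial translates gives
$$|Dw|\le\operatorname{Lip}v+\operatorname{Lip}\psi+2T\operatorname{Lip}F,$$
so the modification has no effect if the ball is large. Also $v\le w\le\psi$. We set $u_k=w$.

Suppose a test function $\varphi$ touches $w$ from below at a point of $Q'$. If $w=\psi$ there, then $\varphi$ touches $\psi$ from below. Otherwise $\varphi_t-\nu\Delta\varphi+(1-\delta)H(D\varphi)\ge F\ge0$. In both cases the first inequality of (S) holds. The second holds in the viscosity sense with source $f_k$.

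Since $Dw$ is bounded, $w_t-\nu\Delta w$ is bounded in the viscosity sense, hence in distributions. Thus $w$ is Lipschitz if $\nu=0$, and lies in $W^{2,1}_{\sigma,\rm loc}$ for all $\sigma<\infty$ if $\nu>0$. In either case both inequalities hold almost everywhere. ∎

## 3. A gradient bound in measure

In this section $Z_\rho=(-\rho,\rho)\times B_\rho$ and
$$\mathcal P[u]=u_t-a\Delta u+bH(Du),\qquad a,b\ge0,\quad a+b=1.$$
Constants do not depend on $a,b$, and depend on $H$ only through $p,\Lambda$. Regular supersolutions of $\mathcal P=0$ are defined as in Section 2.

**Lemma 7 (local comparison).** *Let $U\in C(\overline{Z_5})$ be a viscosity supersolution of $\mathcal P=0$. Let $v\in C^2(\overline{Z_5})$ satisfy $\mathcal P[v]\le\kappa$, where $\kappa\ge0$. For $0<\theta<1$ put $e(t)=\max_{\overline{B_5}}(\theta v-U)_+(t,\cdot)$. Then*
$$\sup_{Z_4}(\theta v-U)\le C\kappa+C\int_{-5}^5\big(e+(1-\theta)^{1-p}e^p\big)\,dt .$$

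*Proof.* Let $\eta$ be a high power of a cutoff function, with $0\le\eta\le1$, $\eta=1$ on $Z_4$ and compact support in $Z_5$. Then on $\{\eta>0\}$
$$|\eta_t|+|\Delta\eta|+|D\eta|^2/\eta+|D\eta|^p/\eta^{p-1}\le C.$$
For $\varepsilon>0$ and a large constant $C_0$, set
$$m(t)=\int_{-5}^t\Big(\varepsilon+\kappa+C_0\big(e+(1-\theta)^{1-p}e^p\big)\Big).$$
It suffices to prove $\eta(\theta v-U)\le m$.

Suppose instead that $\eta(\theta v-U)-m$ has a positive maximum $m_0$. At a maximum point $\eta>0$, and $\varphi=\theta v-(m+m_0)/\eta$ touches $U$ from below. At that point
$$d:=(m+m_0)/\eta=\theta v-U\in(0,e(t)],\qquad D\varphi=\theta Dv+d\,D\eta/\eta .$$
Convexity gives
$$H(D\varphi)\le\theta H(Dv)+\Lambda(1-\theta)^{1-p}d^p|D\eta|^p/\eta^p.$$
Hence
$$0\le\eta\,\mathcal P[\varphi]\le\kappa-m'+C\big(d+(1-\theta)^{1-p}d^p\big).$$
The right side is negative if $C_0\ge C$, a contradiction. ∎

The next lemma is a version of the weak Bernstein method [B] that is uniform in $(a,b)$.

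**Lemma 8.** *Let $u\in C(Z_3)$, with $Du\in L^p$, be a viscosity supersolution and a distributional subsolution of $\mathcal P=0$. If $0\le u\le B$ with $B\geq 1$, then $|Du|\le K_0(N,p,\Lambda,B)$ in $Z_{3/2}$.*

*Proof.* We first claim that, for $0<\beta\le\frac12$,
$$H((1-\beta)\xi+\beta\zeta)\le(1-\beta)H(\xi)+\beta\big(C|\zeta|^p-c|\xi|^p\big).\tag{3.1}$$
Take $0<k\le\frac12$ and $\mu=\beta/(1-k)\in[\beta,2\beta]$. The argument of $H$ equals $(1-\mu)\xi+\mu(k\xi+(1-k)\zeta)$, and $1-\mu=1-\beta-\mu k$. So the left side of (3.1) is at most
$$(1-\beta)H(\xi)-\mu k\Lambda^{-1}|\xi|^p+2^{p-1}\Lambda\mu\,(k^p|\xi|^p+|\zeta|^p).$$
A small $k=k(p,\Lambda)$ gives (3.1).

Let $v$ be a mollification of $u$. It is a smooth subsolution near $\overline{Z_{5/2}}$, with $0\le v\le B$. Fix $\kappa>\max_{\overline{Z_2}}|v-u|$ and put
$$\psi(t,x)=\big((1-t^2/4)(1-|x|^2/4)\big)^{-1},\qquad \phi(y)=2-e^{-y/(2B)}.$$
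In $Z_2$ we have $\psi\ge1$, $|\psi_t|+|D\psi|\le C\psi^2$ and $|\Delta\psi|\le C\psi^3$. On $[0,B]$ we have $1\le\phi\le2$, $c\le\phi'\le1/(2B)$ and $\phi''\le-c$. Define
$$K=\sup_{(t,x)\in Z_2,\ 0<|h|\le1/2}\ \frac{v(t,x+h)-u(t,x)-\kappa}{|h|\,\psi(t,x)\,\phi(v(t,x+h))}.$$

Suppose $K>2B$. The numerator is at most $B$ and is negative for small $|h|$, and $\psi\to\infty$ at $\partial Z_2$. So the supremum is attained, with $0<|h|<\frac12$. Fix this $h$ and put $w=v(\cdot,\cdot+h)$. At the maximum point set
$$\gamma=K|h|\psi\le B,\qquad \beta=\gamma\phi'(w)\in(0,\tfrac12].$$
Stationarity in $h$ gives $(1-\beta)Dw=K\psi\phi(w)\,h/|h|$. Therefore $|Dw|\ge K\psi$.

The function $\varphi=w-K|h|\psi\phi(w)-\kappa$ touches $u$ from below at this point. There $D\varphi=(1-\beta)Dw+\beta\zeta$, where $\zeta=-(\phi/\phi')D\psi/\psi$ satisfies $|\zeta|\le C\psi$. Also
$$\varphi_t-a\Delta\varphi=(1-\beta)(w_t-a\Delta w)+\gamma\Big(a\phi''|Dw|^2+2a\phi'\frac{Dw\cdot D\psi}{\psi}+\phi\,\frac{a\Delta\psi-\psi_t}{\psi}\Big).$$
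Use $\mathcal P[w]\le0$, (3.1), Young's inequality and $\beta\asymp\gamma$. We get
$$0\le\gamma^{-1}\mathcal P[\varphi]\le-c\big(a|Dw|^2+b|Dw|^p\big)+C\big(\psi+a\psi^2+b\psi^p\big).$$
Since $\psi\le a\psi^2+b\psi^p$ and $|Dw|\ge K\psi$, this forces $K\le C$. Now let $v\to u$ and $\kappa\to0$. ∎

**Proposition 9.** *Let $s>\max\{N,p\}$. There is $K=K(N,p,\Lambda,s)\ge1$ such that for every $\varepsilon>0$ there is $\eta=\eta(\varepsilon,N,p,\Lambda,s)>0$ with the following property. If $u$ is a regular supersolution of $\mathcal P=0$ in $Z_6$ and*
$$\langle|Du|^s\rangle_{Z_6}\le6,\qquad\langle\mathcal P[u]\rangle_{Z_6}\le6\eta,$$
*then $|\{|Du|>K\}\cap Z_1|\le\varepsilon|Z_1|$.*

It is essential that $K$ does not depend on $\varepsilon$.

*Proof.* Take any sequence of operators $\mathcal P_n$ and regular supersolutions $u_n$ with $\langle|Du_n|^s\rangle_{Z_6}\le6$ and $g_n=\mathcal P_n[u_n]\to0$ in $L^1(Z_6)$. It suffices to show that $|\{|Du_n|>K\}\cap Z_1|\to0$ along a subsequence, with $K$ depending only on $N,p,\Lambda,s$. The constants $C$ below have this dependence.

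*Step 1: compactness.* We may assume that $\|g_n\|_{L^1}\le1$, $a_n\to a$, $b_n\to b$, and $H_n\to H$ locally uniformly.

Fix $\chi\in C_c^\infty(B_6)$ with integral one. By the equation, $\frac d{dt}\int u_n\chi\,dx$ is bounded in $L^1(-6,6)$. After subtracting constants, Poincaré's inequality shows that $u_n$ is bounded by $C$ in $L^s(-6,6;W^{1,s}(B_6))$. Also $\partial_tu_n$ is bounded in $L^1(-6,6;W^{-k,2}(B_6))$ for large $k$.

Since $s>N$, the embedding $W^{1,s}(B_6)\subset C(\overline{B_6})$ is compact. The Aubin–Lions–Simon lemma [Si, Corollary 4] gives a subsequence with
$$u_n\to u\ \text{ in }L^s(-6,6;C(\overline{B_6})),\qquad Du_n\rightharpoonup Du\ \text{ in }L^s(Z_6).$$
Since $s>p$, we also have $H_n(Du_n)-H(Du_n)\to0$ in $L^1$. By convexity, $\mathcal P[u]\le0$ in distributions.

*Step 2: the limit is a continuous supersolution.* Let $\|\cdot\|$ be the norm of $L^s(-5,5;C(\overline{B_5}))$. For $h\le\frac12$ put
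$$\varpi(h)=\sup\{\|u(\cdot+z)-u\|:\ z\in\mathbb R^{1+N},\ |z|\le h\}.$$
Then $\varpi\le C$ and $\varpi(0+)=0$.

Let $v_\sigma$ be the mollification of $u$ at scale $\sigma\le\frac14$, and let $|z|\le\frac14$. For fixed $\sigma$ we have $\mathcal P_n[v_\sigma(\cdot+z)]\le o(1)$ on $\overline{Z_5}$. Moreover
$$\|\theta v_\sigma(\cdot+z)-u\|\le C(1-\theta)+\varpi(\sigma+|z|).$$
Lemma 7, applied with $U=u_n$, therefore gives
$$\limsup_{n\to\infty}\ \sup_{Z_4}\big(\theta v_\sigma(\cdot+z)-u_n\big)\le C(1-\theta)+C_\theta\,\varpi(\sigma+|z|).\tag{3.2}$$
Letting $n\to\infty$ and then $\sigma\to0$, we obtain for $0<|z|\le\frac14$
$$\theta u(y+z)-u(y)\le C(1-\theta)+C_\theta\,\varpi(2|z|)\quad\text{for a.e. }y\in Z_4.\tag{3.3}$$

First take $\theta=\frac12$. Averaging (3.3) in $z$ with $y$ fixed bounds $u$ from below. Averaging with $y+z$ fixed bounds it from above. So $|u|\le C$ in $Z_{7/2}$.

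Next choose $\theta$ close to $1$ and then $z$ small, and use (3.3) for both $z$ and $-z$. This shows that $\|u(\cdot+z)-u\|_{L^\infty(Z_3)}\to0$ as $z\to0$. Hence $u$ has a continuous representative in $Z_3$, and $v_\sigma\to u$ uniformly there.

Finally take $z=0$ in (3.2), and let $\sigma\to0$ and then $\theta\to1$. We get
$$\limsup_n\ \sup_{Z_3}(u-u_n)\le0.$$
Together with $u_n\to u$ in $L^1$, this shows that $u$ is the lower half-relaxed limit of $u_n$ in $Z_3$. By stability [CIL, §6], $u$ is a viscosity supersolution there. Lemma 8 now gives $|Du|\le K_0$ in $Z_{3/2}$, with $K_0=K_0(N,p,\Lambda,s)$.

*Step 3: the case $a>0$.* Let $\zeta\in C_c^\infty(Z_2)$ equal $1$ on $Z_1$. The functions $F_n=(\partial_t-a_n\Delta)(\zeta u_n)$ are bounded in $L^1$ and have a common compact support. We have $D(\zeta u_n)=D\Gamma_{a_n}*F_n$, where $\Gamma_a$ is the heat kernel of $\partial_t-a\Delta$, and $D\Gamma_{a_n}\to D\Gamma_a$ in $L^1_{\rm loc}$.

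By the Riesz–Kolmogorov criterion, $Du_n$ is precompact in $L^1(Z_1)$. So it converges there to $Du$, and any $K>K_0$ works.

*Step 4: the case $a=0$.* Now $b=1$ and $-\Lambda K_0^p\le u_t\le0$ in $Z_{3/2}$. Thus $u$ is Lipschitz there, and $u_t+H(Du)=0$ almost everywhere. Consequently
$$b_nH_n(Du_n)=g_n-\partial_tu_n+a_n\Delta u_n\longrightarrow H(Du)\quad\text{in }\mathcal D'(Z_{3/2}).$$
Choose a measurable $V\in\partial H(Du)$. It satisfies $|V|\le C$. The functions
$$R_n=H(Du_n)-H(Du)-V\cdot(Du_n-Du)$$
are nonnegative and tend to zero in distributions. Hence $R_n\to0$ in $L^1(Z_1)$. By (H), there is $K=K(K_0,p,\Lambda)>K_0$ such that $R_n\ge1$ wherever $|Du_n|>K$. This proves the proposition. ∎

## 4. Proof of Theorem 1

By Lemma 6 and weak lower semicontinuity, we may assume that $u$ is a regular supersolution in $\frac34Q$, with
$$0\le g\le f+\delta\Lambda|Du|^p .$$
We may also assume $\omega>0$. Put $m=pr$, fix $s$ with $\max\{N,p\}<s<m$, and define $\lambda_0$ by
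$$\lambda_0^p=\frac\omega T+\frac{\nu\omega}{R^2}+\frac{\omega^p}{R^p}.$$
Let $0<\varepsilon<1$, and take $K$ and $\eta\le\varepsilon$ from Proposition 9. Constants written $C$ are independent of $\varepsilon$. Fix $\frac23\le\kappa_1<\kappa_2\le\frac34$.

**The cylinders.** For $\lambda>0$ set
$$\tau(\rho)=\frac{\rho^2}{\nu+\lambda^{p-1}\rho},\qquad P_\rho(t,x)=(t-\tau(\rho),t+\tau(\rho))\times B_\rho(x).$$
For $k\ge1$ we have $k\tau(\rho)\le\tau(k\rho)\le k^2\tau(\rho)$. So the $P_\rho$ are the balls of the metric $\max\{|x-x'|,\tau^{-1}(|t-t'|)\}$, and Lebesgue measure is doubling with constant $2^{N+2}$. The Vitali lemma, Lebesgue's differentiation theorem and the weak $(1,1)$ maximal inequality therefore hold uniformly in $\lambda$ and $\nu$.

Define $\rho_0$ by $\tau(\rho_0)=\omega/(\varepsilon\lambda^p)$. Since $\rho\le\sqrt{\nu\tau(\rho)}+\lambda^{p-1}\tau(\rho)$, we have $P_{10\rho_0}(z)\subset\kappa_2Q$ for all $z\in\kappa_1Q$, provided that
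$$\lambda\ge\lambda_1:=C_\varepsilon(\kappa_2-\kappa_1)^{-2}\lambda_0 .$$
Fix such a $\lambda$.

**The stopping radius.** Let $\mathcal Mg$ be the centred maximal function of $g\mathbf 1_{\kappa_2Q}$ over these cylinders. Let $E$ be the set of Lebesgue points $z\in\kappa_1Q$ of $|Du|^s$ at which
$$|Du(z)|>K\lambda,\qquad\mathcal Mg(z)\le\eta\lambda^p.$$
For $z=(t_0,x_0)\in E$, let $\rho=\rho_z$ be the largest radius in $(0,\rho_0]$ with $\langle|Du|^s\rangle_{P_\rho(z)}\ge\lambda^s$. We claim that
$$|\{|Du|>K\lambda\}\cap P_{5\rho}(z)|\le C\varepsilon|P_\rho(z)|.\tag{4.1}$$

Suppose first that $30\rho\le\rho_0$. With $\ell=5\rho$, put
$$U(t,x)=\frac{u(t_0+\tau(\ell)t,\ x_0+\ell x)}{\lambda\ell},\qquad a=\frac{\nu\tau(\ell)}{\ell^2},\qquad b=\frac{\lambda^{p-1}\tau(\ell)}{\ell}.$$
Then $a+b=1$, and $H_\lambda(\xi)=\lambda^{-p}H(\lambda\xi)$ satisfies (H). Moreover
$$U_t-a\Delta U+bH_\lambda(DU)=b\lambda^{-p}g .$$
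The image of $Z_6$ lies in $P_{30\rho}(z)$ and fills at least a sixth of it. The maximality of $\rho$ and the bound on $\mathcal Mg(z)$ give the hypotheses of Proposition 9, and (4.1) follows.

Suppose next that $30\rho>\rho_0$. Test the equation with a cutoff $\chi$ supported in $P_{10\rho_0}(z)$, equal to $1$ on $P_{5\rho_0}(z)$, and satisfying $|\chi_t|+\nu|\Delta\chi|\le C/\tau(\rho_0)$. This gives
$$\int\chi H(Du)=\int\chi g+\int(u-\inf u)(\chi_t+\nu\Delta\chi)\le C\Big(\eta\lambda^p+\frac{\omega}{\tau(\rho_0)}\Big)|P_{\rho_0}|\le C\varepsilon\lambda^p|P_\rho| .$$
Chebyshev's inequality gives (4.1) in this case too.

**The level-set inequality.** By the choice of $\rho_z$,
$$|P_{\rho_z}(z)|\le2\lambda^{-s}\int_{P_{\rho_z}(z)\cap\{|Du|>\lambda/2\}}|Du|^s.$$
Choose disjoint cylinders $P_{\rho_j}(z_j)$ from this family such that the $P_{5\rho_j}(z_j)$ cover $E$, and sum (4.1). Estimate the set $\{\mathcal Mg>\eta\lambda^p\}$ by the weak $(1,1)$ inequality. For all $\lambda\ge\lambda_1$ we obtain
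$$|\{|Du|>K\lambda\}\cap\kappa_1Q|\le\frac{C\varepsilon}{\lambda^s}\int_{\kappa_2Q\cap\{|Du|>\lambda/2\}}|Du|^s+\frac{C}{\eta\lambda^p}\int_{\kappa_2Q\cap\{g>\eta\lambda^p/2\}}g .$$

Multiply by $\lambda^{m-1}$ and integrate over $\lambda\ge\lambda_1$, using $m>s$ and $m>p$. With $I(\kappa)=\int_{\kappa Q}|Du|^m<\infty$, the result is
$$I(\kappa_1)\le(C\varepsilon+C_\varepsilon\delta^r)\,I(\kappa_2)+C_\varepsilon\int_{\frac34Q}f^r+C_\varepsilon(\kappa_2-\kappa_1)^{-2m}\lambda_0^m|Q| .$$
Choose $\varepsilon$, and then $\delta_0$, so that the first coefficient is at most $\frac12$. The standard iteration lemma [Gi, Lemma 6.1] removes that term and gives
$$\big[|Du|^p\big]_{r,\frac23Q}\le C\big([f]_{r,\frac34Q}+\lambda_0^p\big).$$

**The remaining terms.** The same bound holds for $F=u_t-\nu\Delta u=g-H(Du)$. If $\nu=0$ we are done.

If $\nu>0$, put $\tau_*=c\min\{T,R^2/\nu\}$. Cover $\frac12Q$ by cylinders of duration $\tau_*$ and radius $\sqrt{\nu\tau_*}$, whose doubles lie in $\frac23Q$ and have bounded overlap. On each such cylinder $P$, the interior $L^r$ estimate for the heat equation [LSU, Ch. IV] reads
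$$\int_P|u_t|^r+|\nu D^2u|^r\le C\int_{2P}\big(|F|^r+(\omega/\tau_*)^r\big).$$
Since $\omega/\tau_*\le C\lambda_0^p$, summation gives (1.2). ∎

## 5. Consequences

**Proof of the estimate in Theorem 2.** The solution is bounded and Lipschitz. Extend it by zero for $t<0$ and periodically in $x$. It satisfies (S) with $\delta=0$ on every cylinder. Let $R\to\infty$ in (1.2) and multiply by $T^{1/r}$. The remaining error is $C\omega T^{1/r-1}$, which tends to zero as $T\to\infty$. ∎

**Proof of Corollary 3.** Put $\kappa=p-\alpha(p-1)=\alpha/\beta$. A computation gives
$$1-\frac{N+\kappa}{pr}=\kappa-\frac{N+\kappa}{r}=\alpha.$$
On a cylinder $P\subset\frac12Q$ of radius $\rho$ and duration $\rho^\kappa$, Poincaré's inequality, Hölder's inequality and Theorem 1 give
$$\langle|u-\langle u\rangle_P|\rangle_P\le C\rho\langle|Du|\rangle_P+C\rho^\kappa\langle|u_t|\rangle_P\le C\rho^\alpha.$$
Campanato's criterion for the metric $|x-x'|+|t-t'|^{1/\kappa}$ yields the estimate.

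For optimality, let $U$ solve (1.1) on $\mathbb R^{1+N}$ with $\nu=0$, a nonzero source $0\le f\in C_c^\infty$, and $U=0$ for very negative $t$. Then $U$ is bounded and is nonconstant in both $t$ and $x$. The functions $\rho^\alpha U(\rho^{-\kappa}t,x/\rho)$ solve (1.1) with sources of the same $L^r$ norm. As $\rho\to0$ they stay bounded, while any Hölder seminorm with a larger exponent in either variable diverges. ∎

**Proof of Corollary 4.** By scaling, take $R=1$. The space $W^{2,1}_r(Q)$ embeds in $C(\overline Q)$ and controls $Du$ in $L^{pr}$. So by density we may assume that $u$ is smooth on $\overline Q$.

Extend $f_-$ by zero and let $\mathcal M$ be the parabolic maximal operator. Fix $1<k<q_c$ and put $F=(\mathcal M(f_-^k))^{1/k}$. Then $F$ is bounded, $F\ge f_-$ almost everywhere, and
$$\|F\|_{L^\sigma}\le C\|f_-\|_{L^\sigma}\quad\text{for }\sigma=q_c,\ r.$$
The Coifman–Rochberg lemma [CR] gives $\mathcal MF\le CF$.

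Let $z=2\Gamma_1*(F\mathbf 1_Q)$. Following Hedberg [He], split the convolution at parabolic distance $\rho$ to obtain
$$|Dz|\le C\big(\rho\,\mathcal MF+\rho^{1-p'}\|F\|_{L^{q_c}}\big).$$
Optimizing in $\rho$ gives $|Dz|^p\le C\varepsilon_0^{p-1}F$.

Put $U=u+z$, and let $\delta$ be the constant $\delta_0$ of Theorem 1 for $\Lambda=2$. If $\varepsilon_0$ is small, then
$$\big||Du|^p-|DU|^p\big|\le\tfrac\delta2|DU|^p+C_\delta|Dz|^p\le\tfrac\delta2|DU|^p+F.$$
Since $U_t-\Delta U+|Du|^p=f+2F$, it follows that
$$U_t-\Delta U+(1+\tfrac\delta2)|DU|^p\ge0,\qquad U_t-\Delta U+(1-\tfrac\delta2)|DU|^p\le f+3F.$$
The first inequality holds also in the viscosity sense, because $U\in W^{2,1}_\sigma(Q)$ for all finite $\sigma$. Theorem 1 therefore applies to $U$, with $H=(1+\frac\delta2)|\xi|^p$.

Since $q_c>(N+2)/2$, linear theory gives
$$\|z\|_{L^\infty(Q)}+\|z\|_{W^{2,1}_r(Q)}\le C\|f_-\|_{L^r},\qquad \|z\|_{L^\infty(Q)}\le C\varepsilon_0\le1.$$
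Together with $|Dz|^p\le CF$, this transfers (1.2) from $U$ to $u$. ∎

## 6. The hypotheses are necessary

### The range of $r$: end of the proof of Theorem 2

Let $1<r\le N/p$, so that $N\ge2$. First take $\nu=0$. Let $G=k^{-1}\mathbb Z^N$ and $\tau=C_1k^{-p}$, with $C_1$ a large constant.

Points have zero $W^{1,N}$-capacity. So there is $\phi\in C^\infty(\mathbb T^N)$ with
$$0\le\phi\le1,\qquad \phi=0\text{ on }G,\qquad\int\phi\ge\tfrac12,\qquad\|D\phi\|_{L^N}\le1.$$
Fix a smooth nondecreasing $\vartheta(t)$ that vanishes near $0$ and equals $1$ for $t\ge1$. Let $\chi(t)\in[0,1]$ be smooth, equal to $1$ for $t\le1$ and to $0$ for $t\ge1+\tau$. Put
$$f=\chi\,(\vartheta'\phi+\vartheta^p|D\phi|^p).$$
Since $pr\le N$, the norm $\|f\|_{L^r}$ is bounded independently of $k$.

By comparison, $u=\vartheta\phi$ for $t\le1$, and $0\le u\le\phi$ for all $t$. In particular $u=0$ on $G$. The Hopf–Lax formula gives
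$$u(1+2\tau,x)\le C\operatorname{dist}(x,G)^{p'}\tau^{1-p'}\le\tfrac14$$
if $C_1$ is large. Integrating the equation, we find
$$\int_1^{1+2\tau}\!\!\int_{\mathbb T^N}|Du|^p\ge\tfrac14 .$$
As $k\to\infty$ we have $\tau\to0$. Hence $|Du|^p$ is unbounded in $L^\sigma$ for every $\sigma>1$, although $0\le u\le1$.

Now suppose that $\||Du|^p\|_{L^r}\le C\|f\|_{L^r}$ held for one $\nu>0$. The scaling $u\mapsto Au(A^{p-1}t,x)$ replaces $\nu$ by $A^{p-1}\nu$ and preserves this inequality. It would therefore hold for all $\nu>0$ with the same constant. By vanishing viscosity it would hold for $\nu=0$, a contradiction. ∎

### The lower bound on $f$

Take $\nu=0$, any finite $r>1$, and $G,\tau$ as above. Let $f=-\chi(t)F(x)$, where $\chi\ge0$ is smooth, is supported in $(1,1+\tau)$ and has integral one. Take $F$ smooth, with $0\le F\le1$ and $F=1$ on $G$, and with support so small that $\|f\|_{L^1}+\|f\|_{L^r}\le\frac14$.

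The solution with $u(0)=0$ satisfies $-1\le u\le0$, and $u(1+\tau)=-1$ on $G$. As before, $u(1+2\tau)\le-\frac34$, so
$$\int_1^{1+2\tau}\!\!\int_{\mathbb T^N}|Du|^p\ge\tfrac12.$$
Thus no $L^r$ bound holds.

### Convexity

Let $N\ge2$, $p=2$ and $r>1$. For $0<\eta<1$ put
$$H(\xi)=\max\{|\xi_1\xi_2|,\ \eta|\xi|^2/5\},\qquad\vartheta=\frac{1-\eta}{2-\eta}.$$
Choose $\eta$ so small that $4^r\vartheta^2>1$. We use a staircase laminate, in the manner of Faraco [F].

Suppose a smooth function has constant space-time gradient $(1-\vartheta)P_0+\vartheta P_1$ on a bounded open set. Add to it
$$j^{-1}\chi(z)\,h\big(j(P_1-P_0)\cdot z\big),$$
where $\chi$ is a cutoff for that set and $j$ is large. Here $h$ is smooth and periodic, $-\vartheta\le h'\le1-\vartheta$, and $h'=1-\vartheta$ on nearly a fraction $\vartheta$ of each period. The perturbation is uniformly small. The new gradient stays arbitrarily close to $[P_0,P_1]$, and it equals $P_1$ on an open subset of relative measure arbitrarily close to $\vartheta$.

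In the $(\xi_1,\xi_2)$-plane, $H=\xi_1\xi_2$ is affine on each of the segments
$$[\eta\ell,2\ell]\times\{\ell\},\qquad\{2\ell\}\times[\eta\ell,2\ell]\qquad(\ell>0).$$
They therefore lift to segments in $\{(u_t,Du):u_t+H(Du)=0\}$. Two splittings move $Du$ from $(\ell,\ell)$ to $(2\ell,2\ell)$ on a fraction close to $\vartheta^2$.

Start from the affine solution with $Du=(1,1,0,\dots,0)$ and make $2k$ splittings inside $\frac12Q$. We obtain uniformly bounded smooth functions $u_k$ with
$$|\partial_tu_k+H(Du_k)|\le1,\qquad\int_{\frac12Q}|Du_k|^{2r}\ge c\,(4^r\vartheta^2)^k\to\infty .$$
The functions $u_k+t$ have sources with values in $[0,2]$. So Theorem 1 fails for this nonconvex $H$ of quadratic growth.

## 7. Proof of Theorem 5

Here $H=|\xi|^p$, and $L(V)=c_p|V|^{p'}$ is its Legendre transform. Constants depend only on $N,p$. For $q>1$ and $x,y\ge0$ we shall use
$$x^q-y^q-qy^{q-1}(x-y)\asymp_q(x^{q/2}-y^{q/2})^2.\tag{7.1}$$
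Indeed, the ratio of the two sides extends to a positive continuous function of $x/y\in[0,\infty]$.

### 7.1 A distribution inequality

**Lemma 10.** *There are $A\ge1$ and $0<\theta_0\le1/(2A)$ with the following property. Let $0<\theta\le\theta_0$, and let $u$ be Lipschitz with compact support in $\mathbb R^{1+N}$. Suppose that*
$$u_t+H(Du)\ge-\theta^2\ \text{ in the viscosity sense},\qquad u_t+(1-\theta^2)H(Du)\le\theta^2\ \text{ a.e.}$$
*Then $Y=|Du|^{p/2}$ satisfies $|\{Y>1+A\theta\}|\le\frac13|\{Y>1-A\theta\}|$.*

*Proof.* We compare $u$ with the largest subsolution below it for a slightly steeper Hamiltonian. Put
$$\tilde H=(1+\theta)H-\theta,\qquad \tilde L=\tilde H^*=(1+\theta)^{1-p'}L+\theta,$$
$$v(z)=\inf_{s\ge0,\ V\in\mathbb R^N}\big\{u(z-s(1,V))+s\tilde L(V)\big\},\qquad w=u-v\ge0,\qquad E=\{w>0\}.$$
The function $v$ is Lipschitz. Since $u$ is bounded and Lipschitz, only a bounded set of pairs $(s,V)$ can give a value below $u(z)$. So the infimum is attained, and $E$ is bounded and open.

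*Step 1: the complement of $E$.* At a differentiability point of $u$ outside $E$, the definition of $v$ gives $u_t+\tilde H(Du)\le0$. With the supersolution inequality this gives $H(Du)\le1+\theta$. Hence, up to a null set,
$$\{Y>1+\theta\}\subset E.\tag{7.2}$$

*Step 2: the gradient of $v$ in $E$.* Let $v$ be differentiable at $z\in E$. Let $(s,V)$ be a minimizer, so that $s>0$. Put $z_0=(t_0,x_0)=z-s(1,V)$ and $\xi=Dv(z)$. The cone
$$\Phi(t,x)=u(z_0)+(t-t_0)\,\tilde L\Big(\frac{x-x_0}{t-t_0}\Big)$$
touches $v$ from above at $z$. So $V=D\tilde H(\xi)$ and $v_t(z)=-\tilde H(\xi)$.

The function $v(\cdot+s(1,V))-s\tilde L(V)$ touches $u$ from below at $z_0$. So $(-\tilde H(\xi),\xi)$ is a subgradient of $u$ at $z_0$, and it satisfies the supersolution inequality. It also satisfies the subsolution inequality, because that inequality is convex and subgradients lie in the closed convex hull of the a.e. gradients. These two facts read
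$$\frac{1-\theta}{1+\theta}\le H(\xi)\le1+\theta .$$

Put $\xi'=(1+\theta)^{1/(p-1)}\xi$. Then $V=DH(\xi')$, $|\xi'|=1+O(\theta)$, and
$$L(V)-\tilde L(V)=\big[H(\xi)-H(\xi')-DH(\xi')\cdot(\xi-\xi')\big]+\theta(H(\xi)-1)\le C\theta^2.\tag{7.3}$$
Mollifying the subsolution inequality and integrating along the segment from $z_0$ to $z$ gives
$$u(z)-u(z_0)\le s\big((1-\theta^2)^{1-p'}L(V)+\theta^2\big).$$
With (7.3), this yields
$$w(z)\le C\theta^2s.\tag{7.4}$$

*Step 3: a divergence bound.* Limits of minimizers are minimizers. So every $z\in E$ has a minimizer that satisfies $|V|\asymp1$ and (7.4). Its cone touches $v$ from above and has $D_x^2\Phi(z)\le(C/s)I$. It follows that
$$D_x^2v\le(C\theta^2/w)\,I\quad\text{in }\mathcal D'(E).$$

Let $G$ be a convex $C^2$ function equal to $\tilde H$ for $|\xi|\ge\frac12$. For mollifications $v_\sigma$ we have
$$\operatorname{div}DG(Dv_\sigma)=\operatorname{tr}\big(D^2G(Dv_\sigma)\,D_x^2v_\sigma\big),$$
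with $0\le D^2G(Dv_\sigma)\le CI$ on compact subsets of $E$. Passing to the limit, the field $V=D\tilde H(Dv)$ satisfies $\operatorname{div}V\le C\theta^2/w$ in $\mathcal D'(E)$.

Test this with $(w-\kappa)_+$ and let $\kappa\downarrow0$. Since $\int_Ew_t=0$, we get
$$\int_E(w_t+V\cdot Dw)\ge-C\theta^2|E|.\tag{7.5}$$

*Step 4: conclusion.* Almost everywhere in $E$ we have $v_t+V\cdot Dv=\tilde L(V)$. By the subsolution inequality and (7.3),
$$w_t+V\cdot Dw\le-\big[H(Du)-H(\xi')-DH(\xi')\cdot(Du-\xi')\big]+\theta^2Y^2+C\theta^2 .$$
By Cauchy–Schwarz and (7.1), the bracket is at least $c(Y-|\xi'|^{p/2})^2$. For small $\theta_0$ the right side is therefore at most $-c(Y-1)^2+C\theta^2$. Now (7.5) gives
$$\int_E(Y-1)^2\le C_1\theta^2|E|,$$
with $C_1\ge1$. Take $A=2\sqrt{C_1}$, and decrease $\theta_0$ if necessary. Then $|Y-1|<A\theta$ on at least three quarters of $E$. Together with (7.2), this proves the lemma. ∎

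### 7.2 The upper bounds

By Lemma 6 we may assume that $u$ is Lipschitz in $\frac34Q$. The bounds below pass to the limit by weak lower semicontinuity of the $L^k$ norms.

Normalize $0\le u\le\omega$. Take a cutoff $\chi$ supported in $\frac34Q$ and equal to $1$ on $\frac12Q$, and replace $u$ by $\min\{u,\omega\chi\}$, extended by zero. This does not change $u$ in $\frac12Q$. With $M_1=CM_*$, the new function satisfies
$$u_t+H(Du)\ge-M_1\ \text{ in the viscosity sense},\qquad u_t+(1-\delta)H(Du)\le M_1\ \text{ a.e.}$$

For $y>0$ let $\mu(y)=|\{|Du|^{p/2}>y\}|\le|Q|$. Apply Lemma 10 to $y^{-2/p}u(y^{-2/p'}t,x)$. It gives
$$\mu((1+A\theta)y)\le\tfrac13\mu((1-A\theta)y)\qquad\text{whenever }\max\{\sqrt\delta,\sqrt{M_1}/y\}\le\theta\le\theta_0 .$$

If $\delta=0$, take $\theta=\sqrt{M_1}/y$. Iteration gives $\mu(y)\le C|Q|e^{-cy/\sqrt{M_1}}$, which is the estimate in (b).

If $0<\delta\le\theta_0^2$, take $\theta=\sqrt\delta$. Iteration gives $\mu(y)\le C(\delta,M_1)|Q|\,y^{-c/\sqrt\delta}$, which is the estimate in (a).

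### 7.3 Sharpness

It suffices to take $N=1$. We use an accelerating curve along which travel is cheaper. Examples of this type go back to [KKS] and [CC]. For $-1\le t<0$ put

- $y(t)=|t|^{-\varepsilon}$ and $M=0$ in case (a), with $\varepsilon=c\sqrt\delta\le\frac14$;
- $y(t)=\varepsilon\log(1/|t|)$, $M=1$ and $\delta=0$ in case (b), with $\varepsilon=c$.

Let $\gamma$ and $S$ be given by $\dot\gamma=y^{2/p'}$, $\dot S=L(\dot\gamma)$ and $\gamma(0)=S(0)=0$. Put $\ell=(1-\delta)^{1-p'}L+M$.

Let $-1\le\tau<t\le0$ and $J=(\tau,t)$. By convexity, (7.1) and the monotonicity of $y$,
$$\langle L(\dot\gamma)\rangle_J-L(\langle\dot\gamma\rangle_J)\le C\langle(y-y(\tau))^2\rangle_J\le C\langle(y-y(\tau))^2\rangle_{(\tau,0)}.$$
In case (a) the last mean equals $2\varepsilon^2y(\tau)^2/((1-\varepsilon)(1-2\varepsilon))$, which is at most $C\varepsilon^2L(\langle\dot\gamma\rangle_J)$. In case (b) it equals $2\varepsilon^2$. So for small $c$, in both cases,
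$$S(t)-S(\tau)\le(t-\tau)\,\ell\Big(\frac{\gamma(t)-\gamma(\tau)}{t-\tau}\Big).\tag{7.6}$$

For $t>-1$ define
$$u(t,x)=\inf\Big\{S(\tau)+(t-\tau)\,\ell\Big(\frac{x-\gamma(\tau)}{t-\tau}\Big):\ -1\le\tau\le0,\ \tau<t\Big\}.$$
By (7.6), and by letting $\tau\uparrow t$, we have $u(t,\gamma(t))=S(t)$ for $t\le0$.

*The function $u$ is continuous.* It is upper semicontinuous as an infimum of continuous functions. For lower semicontinuity, let $(t_n,x_n)\to(t,x)$, with almost minimizing times $\tau_n\to\tau$. If $\tau<t$, pass to the limit in the formula. If $\tau=t$, superlinearity forces $x=\gamma(t)$, and the lower limit is at least $S(t)$.

*It is a supersolution.* Off the curve, $u$ is locally the minimum of a compact family of $C^1$ solutions of $u_t+(1-\delta)H(u_x)=M$. So there it is locally Lipschitz, is a viscosity supersolution, and solves this equation almost everywhere.

If $\varphi$ touches $u$ from below at $(t,\gamma(t))$, then along the curve
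$$\int_{t-h}^t\big(\varphi_t+\varphi_x\dot\gamma-L(\dot\gamma)\big)\ge0.$$
The integrand is at most $\varphi_t+H(\varphi_x)$. Dividing by $h$ and letting $h\to0$ gives the supersolution inequality.

*It is a subsolution.* By convexity of $\ell$,
$$u(z)\le u(z-s(1,V))+s\,\ell(V)\quad\text{for } s>0.$$
Mollifications inherit this inequality, so they are classical subsolutions. It follows that $u_x\in L^p_{\rm loc}$ and that (S) holds. Each line $\{x=\text{const}\}$ meets the curve at most once, so the weak derivative $u_t$ is a function, with $|u_t|\le M+|u_x|^p$.

*Its gradient is large.* For small $h$ consider the rectangle $P=(-h,0)\times(\gamma(-h),0)$, and write $y_h=y(-h)$. We have
$$\operatorname{osc}_Pu\ge|S(-h)|\ge c\,h\,y_h^2,\qquad h\le|\gamma(-h)|\le Ch\,y_h^{2/p'}.$$
Morrey's inequality, rescaled to $P$, gives
$$\operatorname{osc}_Pu\le Ch\,[u_t]_{3,P}+C|\gamma(-h)|\,[u_x]_{3,P}.$$
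By the inequalities of Young and Hölder, for every $r\ge3$,
$$y_h^2\le C\big(M+[|u_x|^p]_{3,P}\big)\le C\big(M+h^{-2/r}\,\||u_x|^p\|_{L^r(P)}\big),$$
with $C$ independent of $r$.

In case (a), let $h\to0$. Then $|u_x|^p\notin L^r$ near the origin for any $r>1/\varepsilon=C\delta^{-1/2}$.

In case (b), take $h=e^{-r}$. Then $\||u_x|^p\|_{L^r}\ge cr^2$ for large $r$, on any neighbourhood of the origin. Local integrability of $\exp(\kappa|u_x|^\sigma)$ with $\kappa>0$ would give $\||u_x|^p\|_{L^r}=O(r^{p/\sigma})$. So it fails for every $\sigma>p/2$. ∎
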